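\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ap}{\mathbb A}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\WF}{\mathbf W}
\newcommand{\IF}{\mathbf I}
\newcommand{\PF}{\mathbf P}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\af}{\mathrm{aff}}
\newcommand{\Wr}{\mathrm{wr}}
\newcommand{\unip}{\mathrm{unip}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fdeg}{fdeg}
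\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{On depth-zero representations of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field. With no assumption on the centre, the ramification or the characteristic, we construct a bijection between the irreducible depth-zero representations of $G$ and its tame enhanced L-parameters. It respects twists, central characters, temperedness, discreteness and cuspidality, and it satisfies the formal degree conjecture of Hiraga, Ichino and Ikeda. For unipotent representations this is due to Solleveld.

When the centre of $G$ is an induced torus, we also show that every depth-zero block is equivalent to a unipotent block of another group, compatibly with Plancherel measures.
\end{abstract}

\maketitle
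\tableofcontents

\section*{Introduction}

Let $\mc G$ be a connected reductive group over a non-archimedean local field $F$, and put $G=\mc G(F)$. An irreducible smooth complex $G$-representation has depth zero if the pro-unipotent radical of some parahoric subgroup fixes a nonzero vector in it. These representations should correspond to the tame L-parameters, those that are trivial on wild inertia.

Building on work of Lusztig, Solleveld \cite{Sol1} parametrized the unipotent representations of every such $G$ by unramified L-parameters, and proved the conjecture of Hiraga, Ichino and Ikeda \cite{HII} for them. At the opposite end of the depth-zero spectrum lie the non-singular representations. DeBacker--Reeder \cite{DR} and Kaletha \cite{Kal} treated the supercuspidal ones, and Solleveld--Xu \cite{SX} those with non-singular cuspidal support.

Between these extremes, Fujii \cite{Fu1} parametrized the depth-zero supercuspidal representations of many simple adjoint groups that split over an unramified extension, and checked their formal degrees. Mishra \cite{Mi1} obtained a bijection for supercuspidal representations of tame groups over $p$-adic fields with $p$ large. Zhu \cite{Zhu} proved a categorical form of the tame correspondence for unramified groups. The formal degree conjecture is also known for non-singular supercuspidal representations \cite{Sch,Oh1} and in the principal series of quasi-split groups \cite{Ric}. In this paper we treat all depth-zero representations of all connected reductive $F$-groups.

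Let $\WF\supset\IF\supset\PF$ be the Weil, inertia and wild inertia groups of $F$. For an L-parameter $\phi$, let $S_\phi$ be its centralizer in $G^\vee$. Let $\mc S_\phi$ be the component group of the preimage of $S_\phi/Z(G^\vee)^{\WF}$ in ${G^\vee}_\Sc$. As in \cite{Sol1}, we choose an extension to $Z({G^\vee}_\Sc)$ of the Kottwitz character of $\mc G$. An enhancement $\rho\in\Irr(\mc S_\phi)$ is relevant if $Z({G^\vee}_\Sc)$ acts by that extension. We write $\Phi_{t,e}(G)$ for the set of conjugacy classes of tame L-parameters with a relevant enhancement, and $\Irr_0(G)$ for the set of irreducible depth-zero representations. Cuspidality of $(\phi,\rho)$ is defined in \cite{AMS}.

Let $Z(\mc G)_s$ be the maximal split central torus, and put $S_\phi^\sharp=S_\phi\cap(G/Z(G)_s)^\vee$. Let $\Ad$ be the adjoint representation on $\mathrm{Lie}(G^\vee)/\mathrm{Lie}(Z(G^\vee)^{\WF})$. We use an additive character $\psi$ of order zero and the Haar measures of \cite[\S 2]{Sol1}.

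\begin{thmintro}\label{thm:1}
For every connected reductive $F$-group $\mc G$ there is a bijection
\[
\Irr_0(G)\longrightarrow\Phi_{t,e}(G),\qquad \pi\mapsto(\phi_\pi,\rho_\pi),
\]
with the following properties.
\begin{enumerate}[(a)]
\item If $\pi$ contains a representation of a parahoric subgroup in the Lusztig series of $\theta$, then $\phi_\pi|_\IF$ is conjugate to the inertial parameter $\phi_\theta$ of Section \ref{sec:comp}.
\item It is equivariant for twisting by $H^1(\WF/\PF,Z(G^\vee)^\PF)$.
\item The centre of $G$ acts on $\pi$ by the character attached to $\phi_\pi$ in \cite[\S 10.1]{Bor}.
\item Tempered representations correspond to bounded parameters.
\item Essentially square-integrable representations correspond to discrete parameters.
\item Supercuspidal representations correspond to cuspidal enhanced parameters.
\item If $\pi$ is square-integrable modulo the centre, then
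\[
\fdeg(\pi)=\frac{\dim\rho_\pi}{|S^\sharp_{\phi_\pi}|}\,\big|\gamma(0,\Ad\circ\phi_\pi,\psi)\big| .
\]
\end{enumerate}
Suppose further that $\eta:\mc G_1\to\mc G$ has commutative cokernel and that $\ker\mathrm d\eta$ is central. Then the bijections for $G_1$ and $G$ can be chosen so that, for every tame $\phi$, the L-packet of ${}^L\eta\circ\phi$ is the set of constituents of the pullback of the L-packet of $\phi$.
\end{thmintro}

This extends the bijection of \cite[Theorem 1]{Sol1}, its properties (b)--(f) and the formal degree formula from unipotent to depth-zero representations. It falls short of a canonical correspondence. Our bijection depends on choices, and we do not compare it with other constructions. We also do not extend the statements of \cite{Sol1} on parabolic induction and uniqueness.

The proof goes through a Jordan decomposition for $p$-adic groups. Let $q$ be the cardinality of the residue field, and let $\mathbf a$ denote Artin conductors.

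\begin{thmintro}\label{thm:2}
Suppose that $Z(\mc G)$ is a torus which becomes induced over an unramified extension, for instance that $\mc G$ is adjoint. The category of depth-zero $G$-representations is a product of subcategories $\Rep(G)_\theta$, indexed by tame inertial parameters $\phi_\theta$. For each nonzero factor there is an equivalence
\[
\Rep(G)_\theta\cong\prod\nolimits_b\Rep(H_b)_\unip ,
\]
where the $H_b$ are finitely many inner forms of an unramified group whose dual group is $Z_{G^\vee}(\phi_\theta(\IF))$. Under this equivalence, the Plancherel measure of $G$ is $q^{\mathbf a(\Ad\circ\phi_\theta)/2}$ times that of $H_b$.
\end{thmintro}

Equivalences of this shape were predicted by Dat \cite{Dat}. For principal series of split groups they go back to Roche \cite{Ro}, and there are geometric versions in \cite{LY,DLYZ}. For $\theta=1$ we recover the companion groups of \cite{Sol1}. A depth-zero Hecke algebra is built from an Iwahori--Hecke algebra and a twisted group algebra \cite{Mo1}. Ohara \cite{Oh2} matched the first factor with a unipotent one, see also \cite{Mi2}. The new point in Theorem \ref{thm:2} is the second factor.

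Here is the strategy. We describe both sides of Theorem \ref{thm:1} as equivariant objects in categories attached to the affine Dynkin diagram of a companion group. This is done for representations in Sections \ref{sec:types} and \ref{sec:Hecke}, and for L-parameters in Section \ref{sec:Lpar}. In Section \ref{sec:unip} we turn Solleveld's correspondence into an equivariant equivalence between the underlying categories. Together these steps settle groups with induced centre.

Section \ref{sec:LLC} reaches all other groups by Clifford theory. For that we must match the action of twisting by characters, including its $2$-cocycles. This is the main difficulty. We resolve it with a pinning of all simple affine roots and two observations on the Tits cocycle, namely Lemma \ref{lem:commute} and Step 2 in the proof of Theorem \ref{thm:Hecke}.

\section{Affine pinnings}\label{sec:pin}

Let $k$ be the residue field of $F$, of characteristic $p$. Let $\breve F$ be the completed maximal unramified extension, with residue field $\bar k$. We use arithmetic Frobenius elements $\Fr\in\WF$, and class field theory is normalized so that they correspond to uniformizers. For Bruhat--Tits theory we refer to \cite{KP}.

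\emph{Until Section \ref{sec:LLC} we assume that $Z(\mc G)$ is a torus which is induced over $\breve F$.}

Over $\breve F$ we identify $\mc G$ with its quasi-split inner form, whose Frobenius automorphism is called $\sigma_0$. Let $\mc T$ be a maximal torus of a Borel $F$-subgroup of that form, with normalizer $N\subset\mc G(\breve F)$. Let $T_0$ be the parahoric subgroup of $\mc T(\breve F)$ and $T_{0+}$ its pro-unipotent radical. Then $\ms T=T_0/T_{0+}$ is a $\bar k$-torus with $X_*(\ms T)=X_*(\mc T)^\IF$. The centre of $\mc G$ gives a subtorus $\ms Z$.

As an $\IF$-module, $X_*(\mc T)$ is an extension of two permutation modules, hence their direct sum. Therefore $\Lambda=X_*(\mc T)_\IF$ is torsion-free, and $T^{\vee,\IF}$, $T^{\vee,\PF}$ and $G^{\vee,\PF}$ are connected. Moreover ${G^\vee}_\der$ is simply connected.

Let $\Ap$ be the apartment of $\mc T$ in the reduced building over $\breve F$. Each wall carries two affine roots $\pm\alpha$ whose gradients are roots of the reductive quotients along that wall. They form a set $\Sigma$, and they have coroots $\alpha^\vee\in X_*(\ms T)$. Choose a $\sigma_0$-stable alcove $C$, with a $\sigma_0$-fixed vertex $o$ at which every non-divisible relative root is a root of the reductive quotient. Then
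\[
\tilde W:=N/T_0=\Lambda\rtimes W_0=W_\af\rtimes\Omega_G ,\qquad \Omega_G=X^*(Z(G^\vee)^\IF),
\]
where $W_0$ fixes $o$ and $\Omega_G$ stabilizes $C$.

An \emph{affine pinning} is a choice, for every simple affine root $\alpha$, of a nonzero element $x_\alpha$ of the corresponding root subgroup over $\bar k$. We fix a $\sigma_0$-stable one. Let $A\subset N/T_{0+}$ be the group of elements that stabilize $C$ and permute the $x_\alpha$.

Type $D_{2n}$ will need separate attention. Recall that a cyclic element of a simple Lie algebra is a sum of nonzero root vectors for the simple roots and the lowest root.

\begin{lem}\label{lem:D}
Consider a simply connected group of type $D_{2n}$, $n\geq 2$, over an algebraically closed field of characteristic $\neq2$. Let $Z$ be its centre, $e$ a cyclic element, and $\Omega$ the coweight lattice modulo the coroot lattice. For $1\neq\omega\in\Omega$, let $w_\omega$ be the linear part of the corresponding symmetry of the alcove. Let $L_\omega$ be generated by the root subgroups of the roots that $w_\omega$ negates.
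\begin{enumerate}[(a)]
\item The coweights negated by $w_\omega$ map onto $\{1,\omega\}$. Hence the groups $Z\cap L_\omega$ are the three subgroups of order two in $Z$.
\item Each $w_\omega$ has a lift $m_\omega\in L_\omega$ which fixes $e$, and these lifts commute.
\end{enumerate}
\end{lem}
\begin{proof}
Up to sign and a diagram automorphism, the roots negated by $w_\omega$ are either $\epsilon_1\pm\epsilon_{2n}$ or the $\epsilon_i+\epsilon_{2n+1-i}$. They are pairwise orthogonal, and $w_\omega$ is the product of their reflections. Part (a) can be read off from this.

Let $m$ be a product of lifts of these reflections to the corresponding copies of $SL_2$. The sum of their coroots pairs evenly with every root, so $m^2$ is central. Also, $m$ centralizes the root spaces of the roots fixed by $w_\omega$. Hence $m$ fixes some cyclic element. Up to scalars all cyclic elements are conjugate under the maximal torus, so a conjugate $m_\omega$ of $m$ fixes $e$. The commutator of $m_\omega$ and $m_{\omega'}$ lies in the torus and fixes $e$. As $m_\omega$ normalizes $L_{\omega'}$ and vice versa, it lies in $Z\cap L_\omega\cap L_{\omega'}$. That group is trivial for $\omega\ne\omega'$.
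\end{proof}

Related liftings of $\Omega_G$, for split groups, appear in \cite{Adr}.

\begin{prop}\label{prop:A}
The group $A$ is abelian, and $1\to\ms Z\to A\to\Omega_G\to1$ is exact.
\end{prop}
\begin{proof}
The simple roots at $o$ form a basis of $X^*(\ms T/\ms Z)$, so $A\cap\ms T=\ms Z$. The map $\mc G(\breve F)\to\mc G_\ad(\breve F)$ is onto, and commutators can be computed in $\mc G_\Sc$. Restriction of scalars does not affect our objects. So it suffices to consider one absolutely simple factor of $\mc G_\ad$ over $\breve F$.

The gradients of the simple affine roots satisfy one primitive relation, with coefficients $c_\alpha$. The $\ms T$-orbits of affine pinnings are the fibres of the monomial $\delta=\prod x_\alpha^{c_\alpha}$. The group $\Omega_G$ acts on $\delta$ by a character, and surjectivity means that this character is trivial.

Suppose that the factor is split. A uniformizer $\varpi$ gives a homomorphism $\ev$ from $N/T_{0+}$ to the normalizer of $\ms T$ in the Chevalley group over $\bar k$, which kills all $\lambda(\varpi)$. Via $\ev$, affine pinnings are identified equivariantly with cyclic elements. A Tits lift of $w_\omega$ multiplies $\delta$ by a sign which does not depend on the field, so we may compute it over $\C$. There cyclic elements are semisimple \cite{Kos}, so some basic invariant of the Lie algebra does not vanish on them. Its restriction is a polynomial in $\delta$, of degree at most the Coxeter number $\deg\delta$. It is therefore a multiple of $\delta$, and the sign is $+1$.

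Suppose that the factor is not split. By \cite[\S 1]{Sol1}, $\Omega_G$ is trivial except for $PU_{2n}$ and $PSO^*_{2n+2}$, where it has order two. So we may assume that $p$ is odd. For $PU_{2n}$, take the isometry which exchanges the vectors $e_n,e_{-n}$ of a hyperbolic basis and fixes the others. It has order two, exchanges two simple affine roots and centralizes the other simple root subgroups. So it fixes $\delta$.

For $PSO^*_{2n+2}$, take hyperbolic vectors $e_{\pm1},\dots,e_{\pm n}$ and orthogonal vectors $y,z$ of norms $1,\varpi$. The similitude
\[
g:\quad e_i\mapsto e_{-(n+1-i)},\quad e_{-i}\mapsto\varpi e_{n+1-i}\quad(i>0),\qquad y\mapsto z,\quad z\mapsto\varpi y
\]
has square $\varpi$ and reverses the diagram of an alcove, on which all $c_\alpha$ equal $1$. For odd $n$ it is proper and fixes no node, so it fixes $\delta$. For even $n$ it is improper and acts by $-1$ on the middle root subgroup. The reflection in $z$ is improper as well, and acts by $-1$ on exactly one simple root subgroup. Its product with $g$ is proper and fixes $\delta$.

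Finally, $A$ is a central extension of $\Omega_{G_\ad}$, which is cyclic except in split type $D_{2n}$. In that type we apply $\ev$. The commutators lie in the group of $\bar k$-points of $Z(\mc G_\Sc)$. This group is trivial if $p=2$, and otherwise Lemma \ref{lem:D} applies.
\end{proof}

Since $\Omega_G$ surjects onto $\Omega_{G_\ad}$, we can write the Frobenius automorphism of $\mc G$ as $\sigma=\Ad(\dot\xi)\sigma_0$, with $\dot\xi\in N$ representing an element of $A$. Its image $\xi\in\Omega_G$ gives the Kottwitz character of $\mc G$. The affine pinning is $\sigma$-stable, and $A^\sigma=A^{\sigma_0}$. By Lang's theorem, $A^\sigma\to\Omega_G^\sigma$ is onto, with kernel $\ms Z(k)$.

Each $x_\alpha$ determines a Tits lift $n_\alpha\in N/T_{0+}$ of $s_\alpha$, coming from $\mc G_\Sc$. The $n_\alpha$ satisfy the braid relations, so they define lifts $n(w)$ for $w\in W_\af$. Induction on the length, as in \cite[Lemma 2.1.A]{LS}, gives
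\begin{equation}\label{eq:Tits}
n(w)n(w')=\prod\nolimits_h\alpha_h^\vee(-1)\cdot n(ww').
\end{equation}
Here $h$ runs over the walls that separate $wC$ from both $C$ and $ww'C$, and $\alpha_h\in\Sigma$ vanishes on $h$. Furthermore
\begin{equation}\label{eq:pinned}
n(w)\cdot x_\alpha=x_{w\alpha}\quad\text{whenever $\alpha$ and $w\alpha$ are simple.}
\end{equation}
Indeed, \cite[Proposition 5.5]{Deo} reduces this to finite Weyl groups of rank two, where it is \cite[9.3.5]{Spr}.

\begin{lem}\label{lem:commute}
Let $\mc N$ be the group generated by the $n_\alpha$, and put $\Gamma_0=A^\sigma\times\langle\sigma_0\rangle$. Finitely many pairwise commuting elements of $W_\af\rtimes\Gamma_0$ admit pairwise commuting lifts to $\mc N\rtimes\Gamma_0$. The same holds for the Weyl group of a complex reductive group, with $\Gamma_0$ acting by pinned automorphisms.
\end{lem}
\begin{proof}
The given elements define an action of $\Gamma=\Z^r$ on the set $\mc W$ of walls. For $g\in\Gamma$, let $e_g\in\mathbb F_2[\mc W]$ be the indicator function of the walls between $C$ and $gC$. This is a $1$-cocycle. By Poincar\'e duality and Shapiro's lemma, $H^2(\Gamma,\Z[\mc W])$ is a sum of groups $H_{r-2}(\Gamma_h,\Z)$, so it is torsion-free. Hence $e$ lifts to a cocycle $\tilde e$ with values in $\Z[\mc W]$.

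The exponents in \eqref{eq:Tits} are given by the pointwise product $e_g\cdot g(e_{g'})$. Since $\binom{x+y}2=\binom x2+\binom y2+xy$, the Tits lift becomes a homomorphism on $\Gamma$ once we multiply it by $\prod_h\alpha_h^\vee(-1)^{\binom{\tilde e_g(h)}2}$.
\end{proof}

\section{Companion groups}\label{sec:comp}

Let $\Theta$ be the group of characters of $X_*(\ms T)$ of finite order prime to $p$. Fix a topological generator $\iota$ of $\IF/\PF$. Evaluation at $\iota$ identifies $H^1(\IF/\PF,T^{\vee,\PF})$ with the prime-to-$p$ torsion of $(T^{\vee,\PF})_\iota$. The character group of $(T^{\vee,\PF})_\iota$ contains $X_*(\ms T)$ with $p$-power index, so this torsion group is $\Theta$. For $\theta\in\Theta$, let $\phi_\theta:\IF\to T^\vee\rtimes\IF$ be given by a cocycle in the class $\theta$.

An element $y\in\tilde W\sigma_0$ with linear part $y_0$ acts on $\Theta$ by $\theta\mapsto\theta\circ(qy_0)^{-1}$. Its fixed points are the characters of the finite group $\ms T^y$. We normalize this identification by the correspondence for tori. Thus a depth-zero character of $\mc T(\breve F)^y$ that restricts to $\theta$ has inertial parameter $\phi_\theta$. These definitions make sense for arbitrary $\mc G$.

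Let $W_\theta$ be the stabilizer of $\theta$ in $W_0$, and put
\[
H^\vee=Z_{G^\vee}(\phi_\theta(\IF)),\qquad\Sigma_\theta=\{\alpha\in\Sigma:\theta(\alpha^\vee)=1\}.
\]

\begin{lem}\label{lem:comp}
\begin{enumerate}[(a)]
\item The map $\theta\mapsto\phi_\theta$ identifies $\Theta/W_0$ with the set of conjugacy classes of tame inertial parameters.
\item The group $H^\vee$ is connected, with maximal torus $T^{\vee,\IF}$ and Weyl group $W_\theta$.
\item The stabilizer $\Lambda\rtimes W_\theta$ of $\theta$ in $\tilde W$, together with the walls of $\Sigma_\theta$, is the Iwahori--Weyl group of the split $\breve F$-group dual to $H^\vee$, together with its walls.
\end{enumerate}
\end{lem}
\begin{proof}
(a) This is the classification of semisimple classes in $G^{\vee,\PF}\iota$, see \cite[\S 6]{Bor}.

(b) We have $H^\vee=T^{\vee,\IF}(H^\vee\cap{G^\vee}_\der)$. The second factor is the fixed point group of an automorphism of $({G^\vee}_\der)^\PF$ of order prime to $p$. The latter group is simply connected, except for factors $SO_{2n+1}$ when $p=2$. So the fixed points lift to fixed points in the simply connected cover, and those form a connected group \cite[Theorem 8.2]{Ste}. An element of $W_0$ has a representative centralizing $\phi_\theta$ precisely when it fixes $\theta$.

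(c) Let $\mc O$ be the $\IF$-orbit of a root $\beta^\vee$ of $G^\vee$. Let $c\in X_*(\ms T)$ be the sum of $\mc O$, and $\bar\beta^\vee$ the image of $\beta^\vee$ in $\Lambda$. The orbit contributes the root $\bar\beta^\vee$ to $H^\vee$ if and only if the stabilizer of $\beta^\vee$ in $\IF$ acts trivially, via $\phi_\theta$, on the root space. This action is the product of the pinned action and a tame character of the same order as $\theta(c)$. We go through the directions of walls.

For a direction of type $SL_2$, the pinned action is trivial. All walls have coroot $\pm c$, and two adjacent reflections compose to $\pm\bar\beta^\vee$. So the walls belong to $\Sigma_\theta$ exactly when $\bar\beta^\vee$ is a root of $H^\vee$.

For a direction of type $SU_3$ there are two orbits, with the same sum $c$ and with images $\bar\beta^\vee$ and $2\bar\beta^\vee$. The pinned action is trivial for the first and quadratic for the second. The coroots of the walls alternate between $\pm 2c$ and $\pm c$, with $\pm2c$ at $o$. If $\theta(c)=1$, we get all walls and the root $\bar\beta^\vee$. If $\theta(c)=-1$, then $p$ is odd, and we get every second wall and the root $2\bar\beta^\vee$. Otherwise we get neither walls nor roots.

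In every direction that occurs, $\Sigma_\theta$ has a wall through $o$, and adjacent reflections compose to a root of $H^\vee$. This proves (c).
\end{proof}

Assume from now on that some element of $W_0\sigma_0$ fixes $\theta$. Otherwise $\theta$ occurs on neither side of Theorem \ref{thm:1}. Choose a pinning of $(H^\vee,T^{\vee,\IF})$. Let $\mf a$ be the corresponding alcove of $\Sigma_\theta$ at $o$, and $\Delta$ its affine Dynkin diagram. A unique $\sigma_H\in W_0\sigma_0$ fixes both $\theta$ and $\mf a$. It defines an unramified group $H$ with dual group $H^\vee$, the \emph{companion group} of $(G,\theta)$.

The stabilizer of $(\theta,\mf a)$ in $\tilde W$ is the abelian group $\Omega_H=X^*(Z(H^\vee))$. Write $\Omega_H^\sigma$ for its $\sigma_H$-invariants. Let $\tilde W'\subset\tilde W$ and $\Omega'\subset\Omega_H$ be the preimages of $\Omega_G^\sigma$, and put
\[
B=\{b\in\Omega_H\sigma_H\cap W_\af\,\sigma:\ b\text{ has a fixed point in }\Ap\}.
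\]
The group $\Omega'$ acts on $B$ by conjugation, with finitely many orbits and with stabilizers $\Omega_H^\sigma$. Each $b\in B$ is the Frobenius action for an inner form $H_b$ of $H$.

Let $Y$ be the group of depth-zero characters of $(\mc G/\mc G_\der)(F)$. Every $\chi\in Y$ gives a character of $G$ and a $W_0$-invariant element of $\Theta$. Let $Y_\theta$ be the stabilizer in $Y$ of the orbit $W_0\theta$. For $\chi\in Y_\theta$ there is a unique $a_\chi\in W_0$ with
\[
a_\chi(\theta)\,\chi=\theta\qquad\text{and}\qquad a_\chi\mf a=\mf a .
\]
By uniqueness, $\chi\mapsto a_\chi$ is a homomorphism and $a_\chi$ commutes with $\sigma_H$. Hence $E=\Omega'\rtimes Y_\theta$ acts on $B$ and on $\Delta$. Since $\chi=\theta/a_\chi(\theta)$ is trivial on $\ms Z(k)$, its restriction to $A^\sigma$ descends to a character $\dot\chi$ of $\Omega_G^\sigma$. We also regard $\dot\chi$ as a character of $\Omega'$.

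\section{Matching of types}\label{sec:types}

We first collect what we need about a connected reductive $k$-group $\ms G$. Fix a rational pinning, with torus $\ms T$ and Weyl group $W$. A \emph{Jordan triple} $(\theta,c,u)$ consists of:
\begin{itemize}
\item an element $\theta\in\Theta$;
\item a coset $c\subset W\sigma$ of $W_c=\langle s_\alpha:\theta(\alpha^\vee)=1\rangle$ whose elements fix $\theta$;
\item a unipotent character $u$ of $\ms H_c(k)$, where $\ms H_c$ has torus $\ms T$ and Weyl coset $c$.
\end{itemize}
Cuspidal unipotent characters, their degrees and their Hecke algebra parameters depend only on the Coxeter coset, see \cite[\S\S 2--3]{Sol1}. For a $k$-simple group they are fixed by all automorphisms.

\smallskip\noindent(F1) Suppose that $Z(\ms G)$ is connected. Then $\Irr(\ms G(k))$ is in bijection with the set of $W$-orbits of Jordan triples \cite{Lu1}. The bijection can be chosen equivariant for automorphisms and for characters of $(\ms G/\ms G_\der)(k)$, by \cite[Theorem 7.1]{DM} and \cite[Theorem 3.1]{CS1}. The representation $\tau$ attached to $(\theta,c,u)$ satisfies
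\begin{equation}\label{eq:deg}
\dim\tau/|\ms G(k)|_{p'}=\dim u/|\ms H_c(k)|_{p'} .
\end{equation}
It is cuspidal if and only if $u$ is cuspidal and all cocharacters fixed by $c$ are central \cite[Theorem 3.2.22]{GM}.

\smallskip\noindent(F2) In general, put $\tilde{\ms G}=(\ms G\times\ms T)/Z(\ms G)$. Extend $\theta$ to a $c$-fixed $\tilde\theta$, and let $\tau$ be the restriction to $\ms G(k)$ of the representation $\tilde\tau$ attached to $(\tilde\theta,c,u)$. It is multiplicity free, even after pullback to $\ms G_\Sc(k)$ \cite{Lu2}. Clifford theory and (F1) then give a bijection between the $W$-orbits of Jordan triples and the $\ms G_\ad(k)$-orbits in $\Irr(\ms G(k))$. The length of $\tau$ is the index of $W_c$ in the stabilizer of the triple. Formula \eqref{eq:deg} and the cuspidality criterion remain valid.

\smallskip\noindent(F3) Suppose that $\tau$ is cuspidal and that $\ms G$ is a maximal Levi subgroup of $\ms G'$. The induction of a constituent of $\tau$ has length at most two. Its \emph{parameter} is the ratio $\geq1$ of the two degrees, or $1$ if it is irreducible. The parameter is $1$ if every coroot of $\ms G'$ killed by $\theta$ belongs to $\ms G$. Otherwise it equals the corresponding parameter for $u$, which exceeds $1$. See \cite[Theorem 8.6]{Lu1}, and \cite[\S 3]{Oh2} for disconnected centres.

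\smallskip\noindent(F4) Every $\ms G_\ad(k)$-orbit in $\Irr(\ms G_\Sc(k))$ contains a member that extends to $\ms G_\Sc(k)\rtimes\Gamma$, where $\Gamma$ is the group of pinned $k$-automorphisms that preserve the orbit. For $k$-simple groups this is \cite[Theorem A]{Spa}, and \cite[Theorem 4.1]{CS2} in type $A$. For the few remaining small groups it is elementary: there $\Gamma$ has cyclic Sylow subgroups, and its order is prime to the size of the orbit. The general case follows by taking tensor products.

\smallskip
We return to $G$. Its depth-zero representations are generated by the $\ind_{P_{\mf f}}^G\tau'$, where $\mf f$ is a $\sigma$-stable face of $C$ and $\tau'$ is a cuspidal representation of the reductive quotient $\ms G_{\mf f}(k)$. Two pairs $(\mf f,\tau')$ are associate if some element of $\tilde W^\sigma$ matches the simple roots of the reductive quotients and the representations. Associate pairs generate the same direct factor of $\Rep(G)$, and other pairs generate disjoint factors \cite{Mo1,Mo2}.

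A \emph{cuspidal datum} is a triple $d=(\theta,c,u)$ as follows. The elements of $c\subset W_\af\sigma$ fix $\theta$, and $V=\Ap^c$ is nonempty. The set $c$ is nonempty and consists of all elements of one $W(\Sigma_\theta)$-coset that fix $V$ pointwise. Finally, $u$ is a cuspidal unipotent character of $\ms H_c(k)$.

\begin{prop}\label{prop:types}
The category of depth-zero $G$-representations is a product of subcategories $\Rep(G)_d$, indexed by the $\tilde W'$-orbits of cuspidal data. Each $d$ is $W_\af$-conjugate to a cuspidal Jordan triple for some $\ms G_{\mf f}$, and then $\ind_{P_{\mf f}}^G\tau$ is a progenerator of $\Rep(G)_d$.
\end{prop}
\begin{proof}
By (F1), a Jordan triple for $\ms G_{\mf f}$ is cuspidal if and only if $u$ is cuspidal and $\Ap^c$ is the span of $\mf f^\sigma$. Such a triple is a cuspidal datum.

Conversely, conjugate a given datum by $W_\af$ so that a generic point $x\in V$ lies in a face $\mf f$ of $C$. Let $w\sigma\in c$. Both $x$ and $\sigma x=w^{-1}x$ lie in $\overline C$, so $\sigma x=x$ and $w\in W_{\mf f}$. Since $x$ is generic, $V$ lies in the span of $\mf f$, so it equals the span of $\mf f^\sigma$. Thus $d$ is a cuspidal Jordan triple for $\ms G_{\mf f}$.

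Suppose that $w\in\tilde W'$ maps a cuspidal triple for $\mf f$ to one for $\mf f'$. Then it conjugates $W_{\mf f}\sigma$ to $W_{\mf f'}\sigma$. Let $\bar w\in W_{\mf f'}w$ be the element that matches the simple roots. Then $\bar w\sigma\bar w^{-1}\in W_{\mf f'}\sigma$ preserves the simple roots of $\mf f'$, so it equals $\sigma$. Hence $\bar w\in\tilde W^\sigma$, and the constituents of the two representations $\tau$ are associate. The converse follows from (F2).
\end{proof}

Let $\Rep(G)_\theta$ be the product of the $\Rep(G)_d$ with first entry $\theta$. Moving a generic point of $V$ into $\overline{\mf a}$, we can conjugate such a datum by $W(\Sigma_\theta)$ to the form $(\theta,W_Jb,u)$, with $b\in B$ and $J\subset\Delta$. We then write $d=(b,J,u)$.

By \cite[\S 1]{Lu3}, the stabilizer of $d$ in $W(\Sigma_\theta)$, taken modulo $W_J$, is the Coxeter group $W_d$ generated by the reflections of $V$ in all hyperplanes cut out by $\Sigma_\theta$. It permutes the chambers of $V$ simply transitively, so $(b,J,u)$ is unique. Consequently the factors of $\Rep(G)_\theta$ are indexed by the $\Omega'$-orbits of triples $(b,J,u)$. The stabilizer of $d$ in $\tilde W'$, modulo $W_J$, is $W_d\rtimes\Omega_d$, where $\Omega_d\subset\Omega_H^\sigma$ is the stabilizer of $(J,u)$.

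\section{Matching of Hecke algebras}\label{sec:Hecke}

Let $\mc H_d$ be the Iwahori--Hecke algebra of $W_d$, with the parameters attached to $u$, and put $\mc H_b=\bigoplus_{J,u}\mc H_{(b,J,u)}$. Automorphisms of $\Delta$ act on these algebras by permuting the generators. The Hecke algebra of $H_b$ for the parahoric type $(J,u)$ is $\mc H_d\rtimes\Omega_d$, see \cite[\S 1]{Lu3} and \cite[\S 3]{Sol3}.

Let $\mc C=(\mc C_b)_{b\in B}$ be a family of linear categories with an action of $E$, over its action on $B$. Define $\mc C^{\Omega'}$ as the category of families $(M_b)_{b\in B}$ with isomorphisms $r_\nu:\nu M_b\to M_{\nu b\nu^{-1}}$ that are multiplicative in $\nu\in\Omega'$. We let $Y_\theta$ act on $\mc C^{\Omega'}$ as follows:
\begin{equation}\label{eq:model}
\chi\text{ acts by transport of structure, and then multiplies each }r_\nu\text{ by }\dot\chi(\nu).
\end{equation}

Suppose that an abelian group acts on a linear category, and that $\chi,\chi'$ stabilize a simple object $M$. Choose isomorphisms $i:\chi M\to M$ and $i':\chi'M\to M$. The scalar ratio of $i\circ\chi(i')$ and $i'\circ\chi'(i)$ is the \emph{commutator pairing} of $\chi$ and $\chi'$ at $M$. We call a bijection between simple objects \emph{strongly equivariant} if it is equivariant and preserves these pairings.

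\begin{thm}\label{thm:Hecke}
There is an equivalence $\Rep(G)_\theta\cong\big(\Mod(\mc H_b)\big)_{b\in B}^{\Omega'}$. On simple objects it is strongly $Y_\theta$-equivariant.
\end{thm}
\begin{proof}
It suffices to treat one triple $d$ in each $E$-orbit, together with its stabilizer $E_d$. Conjugating everything by $W_\af$, we may assume that $d$ is a Jordan triple for $\ms G=\ms G_{\mf f}$. Fix $x\in\mf f^\sigma$.

For every $y\in V$ off the walls, the parahoric subgroup $P_y$ has reductive quotient $\ms G(k)$. The representation $\Pi_y=\ind_{P_y}^G\tau$ is spanned by symbols $[g,v]$, with $[gp,v]=[g,\tau(p)v]$. Define $\Psi_{z,y}:\Pi_y\to\Pi_z$ by $[g,v]\mapsto\int_{P_y^+}[gp,v]\,dp$, where the pro-unipotent radical $P_y^+$ has volume $1$. We use the following results of Morris \cite[\S\S 4--7]{Mo1}, see also \cite{AFMO}.

\begin{itemize}
\item[(M1)] The operator $\Psi_{y,z}$ is adjoint to $\Psi_{z,y}$. If no wall separates $y$ from both $y'$ and $z$, then $\Psi_{z,y}\Psi_{y,y'}=\Psi_{z,y'}$. If just one wall of $V$ separates $y$ and $z$, and its parameter is $1$, then $\Psi_{y,z}\Psi_{z,y}$ is a positive scalar that depends only on the wall.
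\item[(M2)] The algebra $\End_G(\Pi_x)$ is a direct sum indexed by the $\bar w\in\tilde W^\sigma$ that preserve the simple roots of $\ms G$. If $n$ lifts $\bar w$, the summand consists of the maps $\Psi_{x,\bar wx}\circ([g,v]\mapsto[gn^{-1},Iv])$ with $I\in\Hom_{\ms G(k)}(\tau,\tau\circ\Ad n)$.
\item[(M3)] Let $\tau'$ be a constituent of $\tau$. Consider the chamber of $x$ for the walls with parameter $q_s>1$. For each of its walls, there is a unique element $T_s$ of $\End_G(\ind_{P_x}^G\tau')$ that is supported on the reflection $s$ and satisfies $(T_s-q_s)(T_s+1)=0$. These elements generate an Iwahori--Hecke algebra, whose basis element $T_w$ is supported on $w$.
\end{itemize}

By (F3), the walls in (M3) are those cut out by $\Sigma_\theta$. Summing over $\tau'$, we obtain $\mc H_d\subset\End_G(\Pi_x)$. By (M1), for $y,z$ in the chamber of $x$ we can rescale $\Psi_{z,y}$ by a positive number to make it unitary. After this rescaling, these operators are transitive.

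\emph{Step 1: operators on $\tau$.} For $e=\nu\chi\in E_d$ put $w=\nu a_\chi$, and define $\bar w\in W_{\mf f}w$ as in Proposition \ref{prop:types}. Then $e\mapsto\bar w$ is a homomorphism. Write $\bar w=w_1\omega$ with $w_1\in W_\af$ and $\omega\in\Omega_G^\sigma$, so that $\omega$ is the image of $\nu$. Lift $\omega$ to $\dot\omega\in A^\sigma$ and put $n=n(w_1)\dot\omega$. This element is fixed by $\sigma$. By \eqref{eq:pinned} it induces a pinned automorphism $\alpha_e$ of $\ms G$, and hence of $\tilde{\ms G}$.

The quotient $\kappa_e=\tilde\theta/w(\tilde\theta)$ kills all coroots and is fixed by $c$. It is therefore a character of $\tilde{\ms G}(k)$, and it extends $\chi$. By (F1) there is an invertible operator $I_e$, unique up to a scalar, with
\[
\tilde\tau(\alpha_eg)\,I_e=\kappa_e(\alpha_eg)\,I_e\,\tilde\tau(g)\qquad(g\in\tilde{\ms G}(k)).
\]
Let $\tau_0$ be the constituent of $\tilde\tau|_{\ms G_\Sc(k)}$ given by (F4), and fix an extension of it. As $\tau_0$ has multiplicity one, $I_e$ preserves it. We normalize $I_e$ so that it acts on $\tau_0$ as $\alpha_e$ does in the extension. (This normalization also appears in \cite[\S 1.2]{Mi2}.) Then $I_eI_{e'}=I_{ee'}$.

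The stabilizer of $\tilde\theta$ in $W_{\mf f}$ is $W_c$, so the $\kappa_e$ with $e\in\Omega_d\cap W_{\mf f}$ are distinct. By (F2), the corresponding $I_e$ form a basis of $\End_{\ms G(k)}(\tau)$. They have trace zero for $e\ne1$.

\emph{Step 2: removing the Tits cocycle.} The formula
\[
R_e[g,v]=\chi(g)^{-1}[gn^{-1},I_ev]
\]
defines isomorphisms $\chi\otimes\Pi_y\to\Pi_{wy}$ that commute with the operators $\Psi$. Let $e'=\nu'\chi'\in E_d$, and use the lift $\dot\omega\dot\omega'$ for $ee'$. Then
\[
R_eR_{e'}=\dot\chi(\nu')\,\tau(t)^{-1}R_{ee'},
\]
where $t$ is the factor from \eqref{eq:Tits}.

For a wall $\mf h$ of $V$, put $t_{\mf h}=\prod_{h\cap V=\mf h}\alpha_h^\vee(-1)$. Choose these $\alpha_h$ positive at $x$. Then they are permuted by $W_{\mf f}$ and by $\sigma$, so $t_{\mf h}\in Z(\ms G)(k)$ and $\tau(t_{\mf h})=\pm1$. This sign is $E_d$-invariant, because $\chi(t_{\mf h})=1$. No wall containing $V$ separates $C$ from $\bar wC$. Hence $t$ is the product of the $t_{\mf h}$ over the walls that separate $wx$ from both $x$ and $ww'x$.

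Let $\ell(e)$ count the walls between $x$ and $wx$ with $\tau(t_{\mf h})=-1$. With $\mathrm i=\sqrt{-1}$ we obtain
\[
\tau(t)=\mathrm i^{\,\ell(e)+\ell(e')-\ell(ee')}.
\]
Since $A^\sigma$ is abelian, the character by which $\ms Z(k)$ acts on $\tau$ extends to a unitary character $\mu$ of $A^\sigma$. The operators $T_e=\mathrm i^{\,\ell(e)}\mu(\dot\omega)\Psi_{x,wx}R_e$ do not depend on the lift $\dot\omega$, and
\begin{equation}\label{eq:Te}
T_eT_{e'}=\dot\chi(\nu')\,T_{ee'} .
\end{equation}

\emph{Step 3: the algebra.} The operator $T_e$ permutes the summands $\ind_{P_x}^G\tau'$. So the uniqueness in (M3) gives $T_eT_sT_e^{-1}=T_{wsw^{-1}}$. By (M1), (M2) and the end of Step 1, the products $T_vT_\nu$ with $v\in W_d$ and $\nu\in\Omega_d$ form a basis of $\End_G(\Pi_x)$. Therefore
\begin{equation}\label{eq:End}
\End_G(\Pi_x)=\mc H_d\rtimes\Omega_d .
\end{equation}
For $j\in\Hom_G(\Pi_x,\pi)$, put $T_s\cdot j=j\circ T_s$ and $e\cdot j=j\circ T_e^{-1}$. This identifies $\Rep(G)_d$ with $\Mod(\mc H_d\rtimes\Omega_d)$, that is, with the equivariant families supported on $\Omega'd$.

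For general $e=\nu\chi$, the element $e\cdot j$ lies in $\Hom_G(\Pi_x,\chi\otimes\pi)$, and \eqref{eq:Te} gives $e\cdot(e'\cdot j)=\dot\chi(\nu')^{-1}(ee')\cdot j$. In \eqref{eq:model}, transport by $\chi$ followed by $r_\nu$ gives a map from the $d$-component of $M$ to that of $\chi M$. These maps obey the same product rule and the same relations with $\mc H_d$. So the two twisting actions agree, together with their commutator pairings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The equivalence, with $b$ running over $B/\Omega'$, follows from Proposition \ref{prop:types} and \eqref{eq:End}. In \eqref{eq:End} the $T_s$ are self-adjoint and the $T_\nu$ are unitary. By Step 1, the canonical trace vanishes on every basis element other than $1$, where it equals $\dim\tau/\vol(P_x)$. So by \cite{BHK} the equivalence preserves temperedness, and it scales Plancherel measures by the ratio of the traces of $1$.

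The volume formula of \cite[\S 2]{Sol1} reads
\begin{equation}\label{eq:vol}
\vol(P_x)=|\ms G(k)|_{p'}\;q^{-(\mathbf a(\mathrm{Lie}\,G^\vee)+\dim\ms T+\dim G^{\vee,\IF})/2}.
\end{equation}
Apply it to $G$ and to $H_b$, and use \eqref{eq:deg}. The ratio of the traces is $q^{m/2}$, with $m=\mathbf a(\mathrm{Lie}\,G^\vee)+\dim G^{\vee,\IF}-\dim H^\vee$. The Swan conductor of $\Ad\circ\phi_\theta$ does not depend on $\theta$, so $m=\mathbf a(\Ad\circ\phi_\theta)$.
\end{proof}

\section{Equivariance of the unipotent correspondence}\label{sec:unip}

Let $Z$ be the centre of ${H^\vee}_\Sc$, and $\Gamma$ its group of pinned automorphisms. Put $\Omega=X^*(Z)$ and $\Xi=\Omega\rtimes\Gamma$. The group $\Xi$ acts on $\Delta$. Every $b=\zeta\gamma\in\Xi$ defines a simply connected $F$-group $H_b^\Sc$ and an algebra $\mc H_b$. Let $\mc R_b$ be the category of finite-dimensional semisimple $\mc H_b$-modules. Its simple objects are the irreducible unipotent representations of $H_b^\Sc$.

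Let $\Phi_\gamma$ be the set of unramified L-parameters with values in ${H^\vee}_\ad\rtimes\langle\gamma\rangle$, not taken up to conjugacy. Let $\mc E_b$ be the category of ${H^\vee}_\Sc$-equivariant vector bundles on finite unions of orbits in $\Phi_\gamma$, on which $Z$ acts by $\zeta$ and connected stabilizers act trivially. Its simple objects are the unramified enhanced L-parameters of $H_b^\Sc$.

The lifts of $\phi\in\Phi_\gamma$ to ${H^\vee}_\Sc$ form a $Z$-torsor, under right multiplication of the image of $\Fr$. For $\nu\in\Omega$, the functions on these torsors that transform by $\nu$ form an equivariant line bundle $\mc L_\nu$. The group $Z$ acts on it by $\nu-\gamma\nu$. We let $\nu$ act by tensoring with $\mc L_\nu$, and $\Gamma$ by transport of structure. This defines an action of $\Xi$ on the family $(\mc E_b)$, over its conjugation action on $b$.

We use the following results of Solleveld.
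\begin{itemize}
\item[(S1)] There is a bijection between the simple objects of $\mc R_b$ and $\mc E_b$ which satisfies (d)--(g) of Theorem \ref{thm:1}. It sends the Steinberg representation to the regular unipotent class, and it is compatible with products and restriction of scalars \cite[Theorem 1]{Sol1}.
\item[(S2)] The unipotent correspondence is functorial \cite[Theorem 3]{Sol2}. Pullback along a central isogeny corresponds to induction of enhancements. Conjugation by an element of the adjoint group with class $\nu\in\Omega^\gamma$ corresponds to tensoring with $\mc L_\nu^{\pm1}$. Automorphisms preserve the matching of L-packets, and for split groups the bijection is equivariant for pinned automorphisms.
\end{itemize}
The sign in (S2) will not matter. It does not affect stabilizers in $\Omega^\gamma$, and for $b=1$ it can be reversed by dualizing all enhancements. Fujii \cite{Fu2} proved an equivariance result related to the next one for supercuspidal representations.

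\begin{prop}\label{prop:U}
There is a $\Xi$-equivariant family of equivalences $\mc R_b\cong\mc E_b$ that satisfies \textup{(d)--(g)} and sends Steinberg representations to the regular unipotent class.
\end{prop}
\begin{proof}
A group action on a semisimple category is determined by the action on simple objects, together with the obstruction class in $H^2(K,\C^\times)$ for each stabilizer $K$. So, for one $b$ in each conjugacy class, we need a bijection that is equivariant for the centralizer $\Xi_b$ and preserves these classes. The required properties are $\Xi$-invariant. They will hold because we only modify (S1) within orbits.

\emph{The action of $b$.} The element $b$ acts trivially on $\mc R_b$. Let $\mc F\in\mc E_b$, and lift $\phi(\Fr)$ to $h\gamma$. Then $\gamma(\phi)=h^{-1}\phi h$, so $h$ maps $\mc F_{\gamma(\phi)}$ to $\mc F_\phi=(\gamma\mc F)_{\gamma(\phi)}$. Replacing $h$ by $hz$ multiplies this map by $\zeta(z)$. We obtain an isomorphism $\mc F\to\mc L_\zeta\otimes\gamma\mc F=b\mc F$. It is natural for $\Gamma$, multiplicative for tensor products, and the identity on each $\mc L_\nu$. Thus it commutes with the action of $\Xi$.

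So, on both sides, $b$ lies in every stabilizer $K$, and its lifts are central in the corresponding extension by $\C^\times$. If $K=\langle b\rangle K_1$, it therefore suffices to compare the classes on $K_1$.

\emph{Reduction to connected $\Delta$.} The group $\Xi_b$ is a product of wreath products, and both categories decompose as tensor products accordingly. So we may assume that $b$ permutes the $r$ components of $\Delta$ transitively, and that $\zeta$ is supported on the first. Let $b_1$ be the restriction of $b^r$ to that component. Then $\Xi_b$ is generated by $b$ and a diagonal copy of the centralizer of $b_1$. We have $\mc R_b=\mc R_{b_1}$, with $q^r$ in place of $q$. Pullback along $\phi(\Fr)\mapsto\phi(\Fr)^r$, projected to the first factor, identifies $\mc E_{b_1}$ with $\mc E_b$. It sends $\mc L_\nu$ to the line bundle of $\sum_{j<r}\gamma^j\nu$. Both identifications are thus equivariant for the centralizer of $b_1$.

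Assume now that $\Delta$ is connected. The Sylow subgroups of any $K\subset\Xi$ are cyclic or dihedral. Hence a class in $H^2(K,\C^\times)$ is determined by its commutator pairings on the Klein four-subgroups of $K$.

\emph{Case $\gamma\neq1$.} Here $\Xi_b=\langle b\rangle\Omega^\gamma$ with $|\Omega^\gamma|\le2$. All classes vanish, and (S2) gives equivariance.

\emph{Case $b=1$.} The bijection is $\Xi$-equivariant by (S2). Any Klein four-subgroup of a stabilizer has the form $\langle\nu,g\rangle$ with $\nu\in\Omega$. The simple object has two $\langle\nu\rangle$-equivariant structures, and the pairing of $\nu$ and $g$ records whether $g$ exchanges them.

Let $H_\nu$ be the split group with fundamental group $\langle\nu\rangle$. In $\mc R_1$, the two structures are the two unipotent representations of $H_\nu$ above the given one. This identification respects $g$, because by (F4) $u$ extends to its stabilizer in the automorphism group of the finite adjoint group. In $\mc E_1$, the two structures are the two enhanced parameters of $H_\nu$ above the given one, see the proof of Lemma \ref{lem:Fourier}. So (S2), applied to $H_\nu$, shows that the pairings agree.

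\emph{Case $1\ne b\in\Omega$.} Every Klein four-subgroup of $\Xi_b$ contains $b$, so all classes vanish. If $\Xi_b=\Omega$, we are done by (S2). Otherwise $\Xi_b=\Omega\rtimes\langle g\rangle$ for an involution $g\in\Gamma$. It then suffices to show two things: the bijection on $\Omega$-orbits respects $g$, and on both sides every $g$-stable orbit contains a $g$-fixed point. There are two possibilities.

First, let $\Delta$ have type $D_n$, with $b$ the class of the vector representation. Then $g$ preserves each $b$-orbit in $\Delta$, so it acts trivially on $\mc R_b$. Let $(\phi,\rho)$ be simple in $\mc E_b$, and lift $\phi$ to $\phi'$ with values in $SO_{2n}(\C)$. Since $\rho(-1)=-1$, the group $S_{\phi'}$ is disconnected, so $\phi'$ has an irreducible orthogonal summand. That summand has odd dimension, as $\phi'$ is unramified. Hence an element of determinant $-1$ centralizes $\phi'$. The component group of $Z_{O_{2n}(\C)}(\phi')$ is abelian, so this element fixes the constituents of $\rho|_{S_{\phi'}}$. These constituents determine $\rho$ up to tensoring with $\mc L_b$, which fixes $\rho$. So $g$ fixes $(\phi,\rho)$.

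Second, let $\Delta$ have type $A_{2m-1}$, with $b$ of order two. The $\Omega$-orbits are the L-packets, so their matching respects $g$. Decompose $\C^{2m}=\bigoplus_j\mathrm{Sym}^{j-1}\otimes M_j$ under $\phi|_{SL_2}$. A relevant enhancement exists only if all occurring $j$ are even. In that case $\prod_j\det(\cdot|M_j)^{j/2}$ is a relevant enhancement. It is quadratic and canonical, so $g$ fixes it when $g$ fixes the class of $\phi$.

On the other side, $\mc R_b$ with its $\Xi_b$-action is the category $\mc R_1$ for $SL_m$, with $q^2$ in place of $q$. If $m=2$, then $g$ acts trivially. Otherwise the case $b=1$ provides fixed points, namely those with trivial enhancement.
\end{proof}

\section{Comparison of Langlands parameters}\label{sec:Lpar}

In this section $\mc G$ is \emph{standard}. By that we mean that $\mc G_\der$ is absolutely simple and simply connected, and that $Z(\mc G)$ is an induced $F$-torus, split if $\mc G_\der$ is an inner form of a split group. Then $Y=H^1(\WF/\PF,Z(G^\vee)^\PF)$.

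Extend $\xi$ to a character of $Z(G^\vee)$, and use its restriction to $Z({G^\vee}_\der)$ to define relevance. By passing through the group $S_\phi Z(G^\vee)$, we identify the relevant enhancements with certain irreducible representations of $S_\phi$. They are the ones on which $Z(G^\vee)^\WF$ acts by $\xi$ and $(S_\phi\cap{G^\vee}_\der)^\circ$ acts trivially.

As $\sigma_H$ fixes $\theta$, it has a lift $f\in N_{G^\vee}(T^\vee)\Fr$ such that $\Fr\mapsto f$ extends $\phi_\theta$ to a parameter $\phi_f$. We may assume that $f$ preserves the pinning of $H^\vee$ and that $\phi_f$ is bounded. Let $\Phi_\theta$ be the set of L-parameters that restrict to $\phi_\theta$. Writing $\phi(\Fr)=hf$ with $h\in H^\vee$ identifies $\Phi_\theta$ with the set of unramified L-parameters of $H$, and it preserves centralizers. Let $\phi_\Sc$ be the image of $\phi$ in ${H^\vee}_\ad\rtimes\langle\sigma_H\rangle$, and let $\bar S_\phi\subset S_{\phi_\Sc}$ be the image of $S_\phi$. We pull the categories of Section \ref{sec:unip} back along $B\to\Xi$.

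\begin{lem}\label{lem:Fourier}
The classes of relevant enhanced parameters $(\phi,\rho)$ with $\phi\in\Phi_\theta$ correspond bijectively to the simple objects $M$ of $(\mc E_b)^{\Omega'}_{b\in B}$. Each nonzero $M_b$ is supported on the orbit of $\phi_\Sc$, is induced from $\rho$, and has rank $[S_{\phi_\Sc}:\bar S_\phi]\dim\rho$.

The correspondence comes from a functor which is natural for pinned automorphisms. For $z\in Z(H^\vee)$, it turns $\phi(\Fr)\mapsto\phi(\Fr)z$ into multiplication of $r_\nu$ by $\nu(z)$.
\end{lem}
\begin{proof}
The map $\phi\mapsto\phi_\Sc$ is an $H^\vee$-equivariant $Z(H^\vee)$-torsor. Over each orbit in the base, its algebra of functions is $\bigoplus_{\nu\in\Omega_H}\mc L_\nu$. Direct image identifies equivariant coherent sheaves on the torsor with equivariant modules over this algebra. The simple sheaves are the irreducible equivariant bundles on single orbits.

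Since $Z(H^\vee)$ acts trivially on the base, such a module is graded by weights $\zeta\in\Omega_H$. Its piece of weight $\zeta$ is an ${H^\vee}_\Sc$-equivariant bundle, which we place at $b=\zeta\sigma_H$. Multiplication by $\mc L_\nu$ supplies the isomorphisms $r_\nu$, for all $\nu\in\Omega_H$. For the sheaf given by $(\phi,\rho)$, the weights are the extensions of the character of $Z(H^\vee)^{\sigma_H}$ on $\rho$. The fibre of the piece of weight $\zeta$ is induced from the representation $\rho\,\zeta$ of $S_\phi Z(H^\vee)$.

It remains to translate relevance. The group $(S_\phi\cap{G^\vee}_\der)^\circ$ is generated by $(S_\phi\cap{H^\vee}_\der)^\circ$ and $(Z(H^\vee)^{\sigma_H}\cap{G^\vee}_\der)^\circ$. The first group acts trivially precisely when the pieces lie in $\mc E_b$. The second acts trivially precisely when the $\sigma_H$-average of $\zeta$ is central in $\mc G$, that is, when $b$ has a fixed point in $\Ap$. The condition on $Z(G^\vee)^\WF$ says that the $\Omega_H$-orbit of $b$ meets $W_\af\sigma$. That intersection is a single $\Omega'$-orbit, with the same stabilizers, so restricting to $B$ loses nothing. The last assertions follow from the construction.
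\end{proof}

\begin{prop}\label{prop:twist}
We can choose $f$, with $\phi_f$ bounded, so that the bijection in Lemma \ref{lem:Fourier} is strongly $Y_\theta$-equivariant for the action \eqref{eq:model}.
\end{prop}
\begin{proof}
Represent $\chi\in Y_\theta$ by a tame cocycle. Then $a=a_\chi$ has a lift $\dot a\in N_{G^\vee}(T^\vee)$ that conjugates $\chi\phi_\theta$ to $\phi_\theta$ and preserves the pinning of $H^\vee$. Twisting by $\chi$ and conjugating by $\dot a$ acts on $\Phi_\theta$ by
\begin{equation}\label{eq:z}
hf\mapsto a(h)\,f\,z_\chi,\qquad\text{for some } z_\chi\in Z(H^\vee).
\end{equation}
By Lemma \ref{lem:Fourier}, it suffices to find pairwise commuting lifts $\dot a$, for a set of generators of $Y_\theta$, such that $z_\chi=\dot\chi$ as characters of $\Omega'$. For $t\in Z(H^\vee)$, replacing $f$ by $ft$ multiplies $z_\chi$ by $a(t)/t$.

The kernel of $\chi\mapsto a_\chi$ is the group $X_\Wr(G)$ of weakly unramified characters. For those we take $\dot a=1$, and then $z_\chi=\dot\chi$. In general $\chi=\theta/a(\theta)$ is trivial on $X_*(\ms Z)$ and on $X_*(\mc T_\Sc)^\IF$. So $Y_\theta/X_\Wr(G)$ embeds in the group of Frobenius-fixed characters of $\pi_1(\mc G_\ad)^\IF$ of order prime to $p$. It is therefore cyclic, unless $p$ is odd and $\mc G_\der$ is an inner form of split $D_{2n}$.

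\emph{The cyclic case.} Choose a unitary $\chi$ that generates $Y_\theta/X_\Wr(G)$. We claim that
\begin{equation}\label{eq:claim}
z_\chi(\nu)=\dot\chi(\nu)\qquad\text{for all $a$-invariant }\nu\in\Omega_H^\sigma .
\end{equation}
The kernel of $\Lambda\to\Omega_H$ is the root lattice of $H^\vee$, a permutation module for $\langle a,\sigma_H\rangle$. Hence $\nu$ lifts to some $\lambda\in\Lambda$ fixed by $a$ and $\sigma_H$.

Let $\mc T_H$ be the form of $\mc T$ with Frobenius action $\sigma_H$. Lift the $\Omega_G$-component of $\lambda$ to $\dot\omega\in A^\sigma$, and apply Lemma \ref{lem:commute} to $\lambda$, $a$ and $\sigma_H$. We obtain an element $t_\lambda\in\mc T_H(F)$ above $\lambda$ that is fixed by $a$ modulo $T_{0+}$. It lies in $\mc N\dot\omega$ modulo $T_{0+}$, so $\chi(t_\lambda)=\dot\chi(\nu)$.

Next apply Lemma \ref{lem:commute} to $G^{\vee,\IF}$. It gives commuting lifts $n_a\in G^{\vee,\IF}$ of $a$ and $f_0\in G^{\vee,\IF}\Fr$ of $\sigma_H$. The group generated by $T^\vee$, $\IF$ and $f_0$ is an L-group for $\mc T_H$, and $n_a$ acts on it by $a\rtimes\mathrm{id}$. This group contains the image of $\phi_f$, which thus defines a depth-zero character $\vartheta$ of $\mc T_H(F)$. As $\dot a\in T^\vee n_a$, equation \eqref{eq:z} with $h=1$ says that
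\[
\chi\cdot(\vartheta\circ a^{-1})=\vartheta\cdot z_\chi
\]
on $\mc T_H(F)$. Evaluating at $t_\lambda$ proves \eqref{eq:claim}.

By \eqref{eq:claim}, the unitary character $z_\chi/\dot\chi$ of $\Omega_H^\sigma$ factors through $1-a^{-1}$. After replacing $f$ by $ft$ for a suitable unitary $t$, we have $z_\chi=\dot\chi$ on $\Omega_H^\sigma$. Multiplying $\dot a$ by elements of $Z(H^\vee)$ changes $z_\chi$ by arbitrary characters of $\Omega_H/\Omega_H^\sigma$. So we can arrange equality on $\Omega'$.

\emph{The non-cyclic case.} We use Lemma \ref{lem:D} on both sides. For $\dot\omega\in A^\sigma$ write $\dot\omega=\lambda(\varpi)\ev(\dot\omega)$. Modulo the centre and the $k$-points of the derived group, $\ev(\dot\omega)$ has a class in $\Omega_{G_\ad}\otimes k^\times$. This class depends additively on the image $\bar\omega\in\Omega_{G_\ad}$, and by Lemma \ref{lem:D} it lies in $\bar\omega\otimes k^\times$. Hence it equals $\bar\omega\otimes c$ for a single $c\in k^\times$. After rescaling $\varpi$, we get $\dot\chi(\omega)=\chi(\lambda(\varpi))$ for all $\chi\in Y_\theta$. Choose $\Fr$ above this $\varpi$. Then $\dot\chi$ is given by $\chi(\Fr)\in Z(G^\vee)$.

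Write $\phi_\theta(\iota)=s\iota$. We may assume that $s$ comes, modulo the centre, from the closed fundamental alcove of $G^\vee$. The group $K=\{a_\chi\}$ then consists of the linear parts of the four symmetries in Lemma \ref{lem:D}. Take the pinning of $H^\vee$ from a cyclic element, and use the commuting lifts $\dot a=m_a$. Then $z_\chi=\chi(\Fr)\,c(a)$, where $c(a)=f^{-1}m_afm_a^{-1}$ is a $1$-cocycle of $K$. It remains to make $c$ trivial.

As $f$ normalizes $L_a$, we have $c(a)\in L_a\cap T^\vee=(1-a)T^\vee$. So $c$ is a coboundary in $T^\vee$ on every cyclic subgroup of $K$. The nodes of the extended diagram give an exact sequence
\[
1\to T^\vee/Z(G^\vee)\to(\C^\times)^{2n+1}\to\C^\times\to1,
\]
which stays exact on $K$-invariants. By Shapiro's lemma, $H^1(K,(\C^\times)^{2n+1})$ is detected on cyclic subgroups. Hence $c(a)=c_0(a)\,a(t)/t$, with $t\in T^\vee$ and $c_0(a)\in Z(G^\vee)\cap L_a$.

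The image of $t$ in $T^\vee/Z(H^\vee)$ is $K$-invariant. The invariants of that torus are connected, since $K$ permutes the simple roots of $H^\vee$. So we can take $t\in Z(H^\vee)$ and absorb it in $f$. By Lemma \ref{lem:D}.a there is only one nontrivial homomorphism $c_0$ of the above kind, namely $a\mapsto a(s)/s$. If it occurs, replace $f$ by $fs^{-1}$.

Now $f$ commutes with all $m_a$. A power of $f$ lies in $Z(H^\vee)^{K,\sigma_H}\times\WF$. So we can make $\phi_f$ bounded by multiplying $f$ with an element of $Z(H^\vee)^{K,\sigma_H}$.
\end{proof}

We write $\doteq$ for equality up to a positive factor that depends only on the group $\mc G$.

\begin{thm}\label{thm:standard}
For standard $\mc G$ there is a strongly $Y$-equivariant bijection $\Irr_0(G)\to\Phi_{t,e}(G)$ that satisfies \textup{(a)--(f)} of Theorem \ref{thm:1}, and satisfies \textup{(g)} with $\doteq$ in place of $=$. It sends the Steinberg representation to a twist of the principal parameter.
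\end{thm}
\begin{proof}
For one $\theta$ in each $Y\times W_0$-orbit, compose Theorem \ref{thm:Hecke}, Proposition \ref{prop:U} and Proposition \ref{prop:twist}. Then extend by twisting. This gives a strongly equivariant bijection with properties (a) and (b), and with the stated effect on the Steinberg representation.

Let $\pi$ correspond to $M$ and to $(\phi,\rho)$. Choose $b$ with $M_b\ne0$, and let $m$ be the length of $M_b$. A simple constituent of $M_b$ gives a unipotent representation $\pi_\Sc$ of $H_b^\Sc$, with parameter $(\phi_\Sc,\rho_\Sc)$. Put $X_s=X_*(Z(\mc G)_s)\subset\Omega_H^\sigma$.

(d) The kernel of $\Omega_H^\sigma\to\Omega$ consists of the $\sigma_H$-invariant characters of $H^\vee$. It acts on $M_b$ by evaluation at $h=\phi(\Fr)f^{-1}$. By \eqref{eq:End}, $\pi$ is tempered if and only if $\pi_\Sc$ is tempered and this action is unitary. Likewise, $\phi$ is bounded if and only if $\phi_\Sc$ is bounded and this action is unitary.

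(e), (f) The representation $\pi$ is essentially square-integrable, or supercuspidal, if and only if $\pi_\Sc$ is so and $[\Omega_H^\sigma:X_s]<\infty$. Similarly, $\phi$ is discrete if and only if $\phi_\Sc$ is discrete and that index is finite. In that case the connected centralizers of $\phi(\WF)$ and $\phi_\Sc(\WF)$ agree modulo their centres. Cuspidality depends only on the restriction of the enhancement to these groups, and $\rho_\Sc$ is contained in the induction of $\rho$.

(g) Let $\mf z$ be the quotient of $\mathrm{Lie}\,Z(H^\vee)$ by its $\sigma_H$-invariants, and put $D(t)=|\det(1-t\sigma_H\,|\,\mf z)|$. The regular representation of $\mc H_d\rtimes(\Omega_d/X_s)$ is induced from that of $\mc H_d$. Together with \eqref{eq:deg}, and \eqref{eq:vol} for $G$ and $H_b^\Sc$, this gives
\begin{equation}\label{eq:fdeg}
\fdeg(\pi)\doteq\fdeg(\pi_\Sc)\,\frac{m}{[\Omega_H^\sigma:X_s]}\,\frac{q^{-\dim H^\vee/2}}{D(q^{-1})} .
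\end{equation}

The representation $\mathrm{Lie}\,G^\vee/\mathrm{Lie}\,H^\vee$ is self-dual and has no $\IF$-invariants. So the absolute value of its $\gamma$-factor at $0$ is $q^{\mathbf a/2}$, where $\mathbf a$ is its Artin conductor \cite[\S 2]{GR}. Therefore
\[
|\gamma(0,\Ad\circ\phi,\psi)|\doteq|\gamma(0,\Ad\circ\phi_\Sc,\psi)|\,\frac{D(1)}{D(q^{-1})}\,q^{-\dim H^\vee/2}.
\]
The group $S_\phi^\sharp$ is the common kernel of the characters $X_s$ on $S_\phi$. It surjects onto $\bar S_\phi$, with a kernel of order $[(\Omega_H)_{\sigma_H}:X_s]=D(1)\,[\Omega_H^\sigma:X_s]$. By Lemma \ref{lem:Fourier}, $[S_{\phi_\Sc}:\bar S_\phi]\dim\rho=m\dim\rho_\Sc$. Hence
\[
\frac{\dim\rho}{|S_\phi^\sharp|}=\frac{\dim\rho_\Sc}{|S_{\phi_\Sc}|}\,\frac m{D(1)\,[\Omega_H^\sigma:X_s]} .
\]
By (g) for $\pi_\Sc$, the product of the last two displays matches \eqref{eq:fdeg}.

(c) The central characters attached to $\pi$ and $\phi$ both restrict to $\theta$ on the parahoric subgroup of $Z(G)$. So their quotient $\delta_\pi$ is a character of a subgroup of $\Omega_G^\sigma$. It is constant on $Y$-orbits. For every character $\delta$ of that subgroup, choose an extension $\tilde\delta\in X_\Wr(G)$, unitary if $\delta$ is. Now replace $\phi_\pi$ by $\tilde\delta_\pi\phi_\pi$. The new map is again a strongly equivariant bijection. It satisfies (c), and it retains the other properties.
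\end{proof}

\section{A local Langlands correspondence}\label{sec:LLC}

Now $\mc G$ is an arbitrary connected reductive $F$-group. Let $\mc T$ be the centralizer of a maximal $\breve F$-split $F$-torus that contains a maximal $F$-split torus.

\begin{lem}\label{lem:depth}
Let $\pi\in\Irr_0(G)$, let $\phi$ be tame, and let $\chi\in H^1(\WF,Z(G^\vee))$. The following are equivalent: $\chi|_\PF$ is trivial; $\chi\phi$ is conjugate to a tame parameter; $\chi\otimes\pi$ has depth zero.
\end{lem}
\begin{proof}
The $\PF$-invariants of $G^\vee/Z(G^\vee)$ and of $T^\vee/Z(G^\vee)$ are connected. So $\chi|_\PF$ is trivial if and only if it dies in $H^1(\PF,G^\vee)$, and also if and only if it dies in $H^1(\PF,T^\vee)$. The first condition means that $\chi\phi$ is tame.

The second means that some prime-to-$p$ power of $\chi|_T$ is weakly unramified, that is, that $\chi$ is trivial on $\mc T(F)_{0+}$. The pro-unipotent radical of a standard parahoric subgroup is generated by $\mc T(F)_{0+}$ and elements from $G_\Sc$. So this condition implies that $\chi\otimes\pi$ has depth zero. Conversely, if $\chi\otimes\pi$ has depth zero, then $\chi$ is trivial on the intersection of two pro-unipotent radicals. Any such intersection contains a conjugate of $\mc T(F)_{0+}$.
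\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose a product $\tilde{\mc G}$ of Weil restrictions of standard groups, with $\tilde{\mc G}_\der=\mc G_\Sc$. Put
\[
\mc G'=\mc G\times_{\mc G_\ad}\tilde{\mc G},\qquad\mc G^+=\tilde{\mc G}\times\mc G'/\mc G_\Sc .
\]
Then $\mc G'\to\mc G$ is surjective, and its kernel is the induced torus $Z(\tilde{\mc G})$. Moreover $\mc G'$ embeds in $\mc G^+$, and both have derived group $\mc G_\Sc$.

For discrete $\phi$ we have $|S_\phi^\sharp|\doteq|\mc S_\phi|$, and the centre of $\mathrm{Lie}\,G^\vee$ contributes a constant to the $\gamma$-factor. So (g) holds up to $\doteq$ if and only if
\[
Q(\pi)=\frac{\fdeg(\pi)\,|\mc S_{\phi_\pi}|}{\dim\rho_\pi\;|\gamma(0,\Ad_{{G^\vee}_\der}\circ\phi_\pi,\psi)|}
\]
is independent of $\pi$.

\emph{Step 1: the group $G^+$.} Theorem \ref{thm:standard} passes to Weil restrictions, by Shapiro's lemma and the inductivity of $\gamma$-factors \cite[Appendix]{FOS}. It also passes to products. So it holds for $\tilde G$ and, by the correspondence for tori, for $G^+$. Let $Y^+=H^1(\WF,Z(G^{+\vee}))$, the character group of $G^+/G_\Sc$. By Lemma \ref{lem:depth}, the bijection extends uniquely to a strongly $Y^+$-equivariant bijection
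\begin{equation}\label{eq:plus}
Y^+\cdot\Irr_0(G^+)\longrightarrow Y^+\cdot\Phi_{t,e}(G^+).
\end{equation}
It satisfies (c)--(f), and $Q$ is constant on it.

\emph{Step 2: lifting from $G'$.} Any $\pi\in\Irr_0(G')$ is contained in an irreducible $G^+$-representation $\pi^+$ \cite{Tad}. Let $U_\Sc\subset G_\Sc$ and $U\subset G^+$ be the pro-unipotent radicals at a facet where $\pi$ has fixed vectors. The group $U/U_\Sc$ embeds in $G^+/G_\Sc$, and it has an eigenvector among the $U_\Sc$-invariants of $\pi^+$. So a twist of $\pi^+$ has depth zero.

Let $\phi$ be a tame parameter for $G'$, and put $\tilde Z=Z(\tilde G^\vee)^\PF$. The obstruction to lifting the adjoint image of $\phi$ to a tame parameter for $\tilde G$ lies in
\[
H^2(\WF/\PF,\tilde Z)=H^1(\IF/\PF,\tilde Z)_\Fr .
\]
Since $\pi_0(\tilde Z)$ is a $p$-group, $H^1(\IF/\PF,\tilde Z)$ is the prime-to-$p$ torsion of a torus. On it $\Fr$ acts by $q^{-1}$ times an automorphism of finite order, so the coinvariants vanish. Hence $\phi$ is the image of a $Y^+$-twist of a tame parameter for $G^+$.

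\emph{Step 3: Clifford theory.} We follow the method used for inner forms of $SL_n$ in \cite{Tad,HS}. Let $X\subset Y^+$ be the character group of $G^+/G'$. Suppose that $\pi^+$ and $(\phi^+,\rho^+)$ correspond under \eqref{eq:plus}. Let $X_0\subset X$ be their common stabilizer, a finite group, and let $X_1$ be the radical of the commutator pairing on $X_0$. Write $|X_0|=nm^2$ with $n=|X_1|$. The algebra $\End_{G'}(\pi^+)$ is a twisted group algebra of $X_0$ with that pairing. So $\pi^+|_{G'}$ has $n$ distinct constituents, each of multiplicity $m$.

Let $\phi$ be the image of $\phi^+$, and $X(\phi^+)$ the stabilizer of $\phi^+$ in $X$. There is an exact sequence
\[
1\to\mc S_{\phi^+}\to\mc S_\phi\to X(\phi^+)\to1 ,
\]
in which $g$ maps to the $\chi$ with $g\phi^+g^{-1}=\chi\phi^+$. An isomorphism between $(\phi^+,\rho^+)$ and its twist by $\chi$ amounts to an intertwiner between $\rho^+$ and its $g$-conjugate. Thus Clifford theory over $\rho^+$ is governed by the same pairing, up to inversion. We get $n$ enhancements $\rho$ of $\phi$ above $\rho^+$, each of dimension $m\,[X(\phi^+):X_0]\dim\rho^+$.

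Both sets of $n$ objects are torsors under $\Irr(X_1)$. The stabilizer of $\pi^+$ in $Y^+$ acts on both through the commutator pairing with $X_1$, so we can match them equivariantly. We do this for one $\pi^+$ in each $Y^+$-orbit, and extend by twisting. A representation or an enhanced parameter of $G'$ determines the $X$-orbit above it, so the result is a bijection. It is equivariant for all characters of $G'/G_\Sc$.

Up to a common twist, matched objects for $G'$ are a depth-zero representation and a tame parameter. By Lemma \ref{lem:depth} and Step 2, our bijection therefore restricts to a bijection $\Irr_0(G')\to\Phi_{t,e}(G')$. Properties (a), (c), (e) and (f) are preserved under restriction. So is (d), because $\pi$ is tempered, or $\phi$ is bounded, precisely when it has a lift with that property.

Suppose that $\pi^+$ is square-integrable modulo the centre, and let $\pi$ be a constituent. The average of the orthogonal projection onto $\pi$, over the compact group $G^+/G'Z(G^+)$, is the scalar $1/nm$. So Schur orthogonality gives $\fdeg(\pi)\doteq\fdeg(\pi^+)/nm$. On the other hand
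\[
\frac{\dim\rho}{|\mc S_\phi|}=\frac m{|X_0|}\,\frac{\dim\rho^+}{|\mc S_{\phi^+}|}=\frac1{nm}\,\frac{\dim\rho^+}{|\mc S_{\phi^+}|}.
\]
Hence $Q$ is constant for $G'$.

\emph{Step 4: descent to $G$.} We have $G=G'/Z(\tilde G)$. The L-parameters of $G$ are the L-parameters of $G'$ whose central character is trivial on $Z(\tilde G)$. Since $Z(\tilde{\mc G})$ is induced, this identification preserves depth zero, tameness and the groups $\mc S_\phi$. By (c), the bijection for $G'$ restricts to a bijection for $G$. It satisfies (a)--(f), and $Q$ is constant on it.

The Steinberg representation is sent to a twist of the principal parameter. For that pair (g) holds exactly, by \cite[\S 3.3]{HII} and \cite[Theorem 1]{Sol1}. As $Q$ is constant, (g) holds for every $\pi$.

Finally, a homomorphism $\eta$ as in the theorem identifies the adjoint groups. So we can use the same $\tilde{\mc G}$, with the same bijection, for $\mc G_1$ and $\mc G$. The induced map $\mc G_1^+\to\mc G^+$ is the identity on $\tilde{\mc G}$ times a homomorphism of tori, so it respects \eqref{eq:plus}. By Step 3, the L-packet of $\phi$ consists of the constituents of the L-packet of any lift $\phi^+$. The assertion about $\eta$ follows.
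\end{proof}

\begin{thebibliography}{AFMO}

\bibitem[Adr]{Adr} M. Adrian, \emph{A remark on the Kottwitz homomorphism}, Manuscripta Math. 155 (2018).

\bibitem[AFMO]{AFMO} J. Adler, J. Fintzen, M. Mishra, K. Ohara, \emph{Structure of Hecke algebras arising from types}, arXiv:2408.07801.

\bibitem[AMS]{AMS} A.-M. Aubert, A. Moussaoui, M. Solleveld, \emph{Generalizations of the Springer correspondence and cuspidal Langlands parameters}, Manuscripta Math. 157 (2018).

\bibitem[BHK]{BHK} C. Bushnell, G. Henniart, P. Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. 13 (2011).

\bibitem[Bor]{Bor} A. Borel, \emph{Automorphic L-functions}, Proc. Sympos. Pure Math. 33.2 (1979).

\bibitem[CS1]{CS1} M. Cabanes, B. Sp\"ath, \emph{Equivariance and extendibility in finite reductive groups with connected center}, Math. Z. 275 (2013).

\bibitem[CS2]{CS2} M. Cabanes, B. Sp\"ath, \emph{Equivariant character correspondences and inductive McKay condition for type A}, J. reine angew. Math. 728 (2017).

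\bibitem[Dat]{Dat} J.-F. Dat, \emph{A functoriality principle for blocks of $p$-adic linear groups}, arXiv:1603.07238.

\bibitem[Deo]{Deo} V. Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra 10 (1982).

\bibitem[DLYZ]{DLYZ} G. Dhillon, Y.W. Li, Z. Yun, X. Zhu, \emph{Endoscopy for metaplectic affine Hecke categories}, arXiv:2507.16667.

\bibitem[DM]{DM} F. Digne, J. Michel, \emph{On Lusztig's parametrization of characters of finite groups of Lie type}, Ast\'erisque 181--182 (1990).

\bibitem[DR]{DR} S. DeBacker, M. Reeder, \emph{Depth-zero supercuspidal L-packets and their stability}, Ann. of Math. 169 (2009).

\bibitem[FOS]{FOS} Y. Feng, E. Opdam, M. Solleveld, \emph{Supercuspidal unipotent representations: L-packets and formal degrees}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[Fu1]{Fu1} A. Fujii, \emph{Parametrization of supercuspidal representations of depth zero for some simple adjoint groups}, arXiv:2504.17225.

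\bibitem[Fu2]{Fu2} A. Fujii, \emph{The local Langlands correspondence of essentially unipotent supercuspidal representations for disconnected reductive groups}, arXiv:2604.25198.

\bibitem[GM]{GM} M. Geck, G. Malle, \emph{The character theory of finite groups of Lie type}, Cambridge University Press, 2020.

\bibitem[GR]{GR} B. Gross, M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

\bibitem[HII]{HII} K. Hiraga, A. Ichino, T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, and its correction, J. Amer. Math. Soc. 21 (2008).

\bibitem[HS]{HS} K. Hiraga, H. Saito, \emph{On L-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[Kal]{Kal} T. Kaletha, \emph{Supercuspidal L-packets}, arXiv:1912.03274.

\bibitem[Kos]{Kos} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).

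\bibitem[KP]{KP} T. Kaletha, G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.

\bibitem[LS]{LS} R. Langlands, D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).

\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Princeton University Press, 1984.

\bibitem[Lu2]{Lu2} G. Lusztig, \emph{On the representations of reductive groups with disconnected centre}, Ast\'erisque 168 (1988).

\bibitem[Lu3]{Lu3} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995).

\bibitem[LY]{LY} G. Lusztig, Z. Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).

\bibitem[Mi1]{Mi1} M. Mishra, \emph{Local Langlands correspondence for tame supercuspidal representations}, arXiv:2605.05201.

\bibitem[Mi2]{Mi2} M. Mishra, \emph{Enhanced Jordan decomposition for Bruhat--Tits quotients and affine Hecke algebras at depth zero}, arXiv:2612.10639.

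\bibitem[Mo1]{Mo1} L. Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. 114 (1993).

\bibitem[Mo2]{Mo2} L. Morris, \emph{Level zero G-types}, Compositio Math. 118 (1999).

\bibitem[Oh1]{Oh1} K. Ohara, \emph{On the formal degree conjecture for non-singular supercuspidal representations}, Int. Math. Res. Not. (2023).

\bibitem[Oh2]{Oh2} K. Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv:2505.16040.

\bibitem[Ric]{Ric} G. Ricci, \emph{Formal degree of principal series of quasi-split groups}, arXiv:2604.14823.

\bibitem[Ro]{Ro} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ec. Norm. Sup. 31 (1998).

\bibitem[Sch]{Sch} D. Schwein, \emph{Formal degree of regular supercuspidals}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Sol1]{Sol1} M. Solleveld, \emph{On unipotent representations of ramified $p$-adic groups}, Represent. Theory 27 (2023), arXiv:1912.08451.

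\bibitem[Sol2]{Sol2} M. Solleveld, \emph{Langlands parameters, functoriality and Hecke algebras}, Pacific J. Math. 304 (2020).

\bibitem[Sol3]{Sol3} M. Solleveld, \emph{A local Langlands correspondence for unipotent representations}, Amer. J. Math. 145 (2023).

\bibitem[Sp\"a]{Spa} B. Sp\"ath, \emph{Extensions of characters in type D and the inductive McKay condition, II}, arXiv:2304.07373.

\bibitem[Spr]{Spr} T.A. Springer, \emph{Linear algebraic groups}, 2nd ed., Birkh\"auser, 1998.

\bibitem[Ste]{Ste} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[SX]{SX} M. Solleveld, Y. Xu, \emph{Hecke algebras and local Langlands correspondence for non-singular depth-zero representations}, arXiv:2411.19846.

\bibitem[Tad]{Tad} M. Tadi\'c, \emph{Notes on representations of non-archimedean $SL(n)$}, Pacific J. Math. 152 (1992).

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

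\end{thebibliography}

\end{document}
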